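\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{rmk}{Remark}[section]
\numberwithin{equation}{section}

\def\p{\partial}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\W{\mathbb{W}}
\def\e{\epsilon}
\def\cA{{\mathcal A}}
\def\cF{{\mathcal F}}
\def\cH{{\mathcal H}}
\def\cL{{\mathcal L}}
\def\cV{{\mathcal V}}
\def\fm{\mathfrak m}
\def\vol{\operatorname{vol}}
\def\lct{\operatorname{lct}}
\def\MA{\operatorname{MA}}
\def\Re{\operatorname{Re}}

\begin{document}

\title{Fano fibration and $H$-functional}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend He's $H$-functional from Fano manifolds to arbitrary klt log Fano fibration germs, normalizing the Ricci potential by a Bergman kernel. We prove that $H\geq-\log\W$, where $\W$ is the weighted volume of Sun and Zhang. No regularity, completeness or symmetry of the metric is required. We show that this bound is optimal for every germ, and that a current attaining it is a K\"ahler-Ricci soliton. For smooth metrics on Fano manifolds these are the theorems of He and of Dervan-Sz\'ekelyhidi. One consequence is an analytic formula for the normalized volume of any klt singularity.
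\end{abstract}

\maketitle

\section{Introduction}

Let $\omega$ be a K\"ahler metric in the first Chern class of a Fano manifold, with normalized Ricci potential $h$. W.~He \cite{He} proved that $H(\omega)=\int he^h\omega^n$ is at least the invariant $N_X$ of Tian-Zhang-Zhang-Zhu \cite{TZZZ}, with equality exactly for K\"ahler-Ricci solitons. This constant need not be optimal. Dervan-Sz\'ekelyhidi \cite{DS} found the optimal one, namely the supremum of the $H$-invariants of all degenerations, and Hisamoto \cite{His} gave a second proof. Han-Li \cite{HL} expressed it through valuations, and Blum-Liu-Xu-Zhuang \cite{BLXZ} completed the algebraic theory for log Fano pairs.

A shrinking soliton need be neither compact nor smooth. Sun-Zhang \cite{SZ} showed that the natural setting is that of Fano fibrations, which include Fano varieties, klt singularities and the contractions of the minimal model program. They attached to each germ a weighted volume $\W$. The non-Archimedean theory of $\W$ is due to Han-Miao-Qi-Wang-Zhang \cite{HMQWZ}; for uniqueness and K-polystability of shrinkers see Esparza-Zhang \cite{EZ}. To our knowledge, the inequality of He and the formula of Dervan-Sz\'ekelyhidi have not been obtained in this setting. A first obstacle is that the Ricci potential is now defined only up to pluriharmonic functions, and its entropy is unbounded below even for the flat metric on $\C$.

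We remove this ambiguity with the Bergman kernel at the base point. The resulting functional satisfies $H\geq-\log\W$ on every klt log Fano fibration germ, for all positive currents on which it is defined, and equality forces the soliton equation. The infimum of $H$ is exactly $-\log\W$, whether or not a soliton exists. In particular, Li's normalized volume \cite{Li} of a klt singularity is determined by the entropy of K\"ahler metrics.

The lower bound follows He's scheme of Jensen's inequality plus convexity along a ray. Our ray comes from a test curve as in Ross-Witt Nystr\"om \cite{RWN}. We use Berndtsson's convexity of the Bergman kernel \cite{B06} in the manner of \cite{BL}, and partial Bergman kernels as in Berman \cite{Ber}. The equality case is modelled on \cite{B15}. For optimality we discretize a flow of K\"ahler-Ricci type (compare \cite{Rub}), estimate its action (compare \cite{Lem}), and extract a valuation from a limiting test curve (compare \cite{His,DZ}). No Gromov-Hausdorff theory is needed.

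Section 2 contains the definitions, the main theorem and its proof. Section 3 specializes the theorem to klt singularities and to pseudoconvex domains.

\section{Fano fibration and $H$-functional}

\subsection{$H$-functional on Fano fibrations}

Let $\varpi:(X,\Delta)\to Z\ni o$ be a \emph{log Fano fibration germ} over $\C$. Thus $(X,\Delta)$ is a klt pair of dimension $n\geq1$ with $\Delta$ an effective $\mathbb Q$-divisor, $Z$ is affine, $o$ is a closed point, $\varpi$ is projective with $\varpi_*\mathcal O_X=\mathcal O_Z$, and $L=-(K_X+\Delta)$ is $\varpi$-ample. Let $U\subset Z$ be a connected Stein neighborhood of $o$, for instance $U=Z$, and put $X_U=\varpi^{-1}(U)$. We identify holomorphic functions on $U$ and on $X_U$.

Metrics are written additively, and $dd^c=\frac{\sqrt{-1}}{2\pi}\p\bar\p$. A plurisubharmonic (psh) metric $\phi$ on $L|_{X_U}$ has a curvature current $\omega=dd^c\phi$. It also defines a measure $e^{-\phi}$, which on $X_{reg}$ is locally $e^{-\varphi}d\lambda$ with $d\lambda$ Lebesgue measure and $dd^c\varphi=\omega+[\Delta]$. By $\omega^n$ we mean the $n$-th power of the absolutely continuous part of $\omega$. Set
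\[
\cF(\phi)=-\log\inf\Big\{\int_{X_U}|f|^2e^{-\phi}:\ f\in\mathcal O(U),\ f(o)=1\Big\}.
\]
Call $\phi$ \emph{admissible} if $\cF(\phi)>-\infty$. The infimum is then attained by a unique $f_\phi$, a multiple of the Bergman kernel at $o$. We define
\begin{equation}\label{E-H}
\mu=e^{\cF(\phi)}|f_\phi|^2e^{-\phi},\qquad h=\log\frac{\mu}{\omega^n},\qquad H(\phi)=\int_{X_U}h\,d\mu.
\end{equation}
We will see that the negative part of $h$ is integrable, so $H(\phi)\in(-\infty,\infty]$. The measure $\mu$ has mass one, and minimality of $f_\phi$ gives
\begin{equation}\label{E-rep}
\int (f/f_\phi)\,d\mu=f(o)\qquad\text{for all holomorphic }f\in L^2(e^{-\phi}).
\end{equation}
If $\omega$ is K\"ahler, then $Ric(\omega)-\omega=dd^ch$ away from $\Delta\cup\{f_\phi=0\}$. So $h$ is a Ricci potential, centered at $o$ by \eqref{E-rep}. Some centering is necessary. For the flat metric on $\C$ and $0\leq a<1$, the normalized Ricci potential $-|z|^2+a\Re z^2+\frac12\log(1-a^2)$ has entropy $-1+\frac12\log(1-a^2)$.

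We call $\phi$ a \emph{K\"ahler-Ricci soliton} if $H(\phi)<\infty$ and there is a holomorphic vector field $\xi$ on $(X_U)_{reg}\setminus\{f_\phi=0\}$ such that, as distributions,
\begin{equation}\label{E-sol}
\cL_\xi\mu=(h-H(\phi))\mu.
\end{equation}
Writing $\mu=e^{-\varphi}d\lambda$, the chain rule turns this into $h-H=\operatorname{div}\xi-\xi(\varphi)$. Hence
\begin{equation}\label{E-grad}
\sum_i\xi^i\varphi_{i\bar k}=-h_{\bar k}.
\end{equation}
For a K\"ahler metric this says that $\nabla^{1,0}h=-\xi$ is holomorphic, the usual soliton equation.

Next we recall the weighted volume. Let $\cV$ be the set of quasi-monomial valuations of $X$ centered in $\varpi^{-1}(o)$; it contains the trivial valuation if $Z$ is a point. Let $A(v)$ be the log discrepancy with respect to $(X,\Delta)$, and let $R_k=H^0(X,kL)$, with $k$ always sufficiently divisible. Put
\[
\vol_v(s)=\liminf_{k\to\infty}\frac{n!}{k^n}\dim\big(R_k/\{v\geq ks\}\big),\qquad
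\W(v)=e^{A(v)}\int_0^\infty e^{-s}\vol_v(s)\,ds.
\]
Up to the factor $n!$, the weighted volume of \cite{SZ} is $\W=\inf_{\cV}\W(v)$. By \cite[Theorem 1.1]{HMQWZ}, the weighted volume has a unique minimizer $v_0$ among all valuations over $o$, and $v_0\in\cV$. We use this fact only for part (2) below.

Finally, let $\cH$ be the set of admissible, locally bounded psh metrics on $X$ whose curvature is a smooth K\"ahler form on $X_{reg}\setminus\Delta$.

\begin{thm}\label{T-main}
Let $(X,\Delta)\to Z\ni o$ be a log Fano fibration germ.
\begin{enumerate}
\item For every $U$ and every admissible psh metric $\phi$ on $L|_{X_U}$,
\[
H(\phi)\geq-\log\W.
\]
\item Equality holds if and only if $\phi$ is a K\"ahler-Ricci soliton and
\begin{equation}\label{E-DH}
\omega^n\{A(v_0)+H(\phi)-h<s\}=\vol_{v_0}(s)\quad\text{for almost all }s\in\R.
\end{equation}
If $X$ is smooth, $\Delta=0$ and $\omega$ is a complete K\"ahler metric on $X$, then equality holds if and only if $\phi$ is a K\"ahler-Ricci soliton.
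\item The bound is always optimal: $\inf_{\cH}H=-\log\W$.
\end{enumerate}
\end{thm}

\begin{rmk}
On a Fano manifold $f_\phi=1$, and $H+\log c_1(X)^n$ is He's functional divided by the volume. The bound $N_X$ comes from the valuation induced by the extremal vector field, and (3) is the theorem of \cite{DS} in the form given in \cite{HL}. For incomplete metrics \eqref{E-DH} cannot be omitted: $\phi=2\log(1+|z|^2)$ on $\C$ is Einstein, but $H(\phi)=-\log2>-1=-\log\W$. We prove (3) over the affine base $Z$, and do not claim it over every Stein subset $U$.
\end{rmk}

The proof needs two preparations. By a \emph{Stein chart} we mean $\Omega=X'\cap X_U$, where $X'\subset X_{reg}$ is an affine Zariski open set with an \'etale map to $\C^n$. It is a Stein manifold with global flat coordinates, and such charts cover $(X_U)_{reg}$. Since $\Delta\geq0$ and $X$ is normal, a holomorphic section which is $L^2$ for a psh weight off a proper analytic subset extends to $X_U$. So $L^2$ estimates can be carried out on $\Omega$.

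\begin{prop}[Berndtsson]\label{P-convex}
Let $\phi_t$ be admissible metrics, uniformly Lipschitz in $t$, such that $\phi_{\tau+\bar\tau}(x)$ is psh in $(x,\tau)$. Then $\cF(\phi_t)$ is convex.
\end{prop}

\begin{proof}
We follow Guan-Zhou \cite{GZ}. Write $\cF(\tau)=\cF(\phi_{\tau+\bar\tau})$, let $\|\cdot\|_\tau$ be the corresponding norm, and let $\langle\cdot\rangle$ be the mean over a disc centered at $\tau_0$. The optimal $L^2$ extension theorem \cite{Blo,GZ} on $\Omega$ extends the extremal function at $\tau_0$ to a holomorphic $F(x,\tau)$ with $\langle\|F\|_\tau^2\rangle\leq e^{-\cF(\tau_0)}$. Then
\[
0\leq\langle\log|F(o,\tau)|^2\rangle\leq\langle\cF\rangle+\langle\log\|F\|^2_\tau\rangle\leq\langle\cF\rangle-\cF(\tau_0).
\]
So the continuous function $\cF(\tau)$ is subharmonic, and it depends only on $\Re\tau$.
\end{proof}

Embed $Z\subset\C^N$ with coordinates $z$ generating the maximal ideal $\fm$ of $o$. Choose $r$ and $\sigma_0,\dots,\sigma_M\in R_r$ generating $\bigoplus_jR_{jr}$ over $R_0$. They embed $X$ in $\C^N\times\mathbb P^M$. Let $Y$ be a log resolution of the closure of $X$ in $\mathbb P^N\times\mathbb P^M$, containing $X_{reg}\setminus\Delta$ with simple normal crossing complement. For $m\geq1$ let $L_m$ be the pull-back of $\mathcal O(m,1/r)$ to $Y$. It is big, agrees with $L$ over $X$, and carries the smooth semipositive metric
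\[
\chi_m=\tfrac1r\log\sum|\sigma_i|^2+m\log(1+|z|^2).
\]
Locally on $Y$,
\begin{equation}\label{E-snc}
e^{-\chi_m}=\prod|y_i|^{2b_i}\cdot(\text{smooth volume form}),\qquad b_i>-1\text{ over }X.
\end{equation}
Since $\sum v(y_i)\leq A_Y(v)$, it follows that $A_Y(v)\leq CA(v)$ on $\cV$. Define $\vol_{v,m}$ and $\W_m(v)$ as above, with $H^0(Y,kL_m)$ in place of $R_k$, and put $V_m=(L_m^n)$.

\begin{prop}\label{P-vol}
There are $C,c_0>0$ such that for all $m\geq1$, $v\in\cV$ and $s>0$:
\begin{enumerate}
\item[(a)] $\vol_{v,m}(s)\leq\vol_v(s)\leq C(1+s/v(\fm))^n$, and the first inequality is an equality if $s\leq m\,v(\fm)$;
\item[(b)] $\vol_{v,m}(s)\geq c_0\min(1,s/A(v))^n$ if $v$ is divisorial.
\end{enumerate}
\end{prop}

\begin{proof}
The subspace $H^0(Y,kL_m)\subset R_k$ surjects onto $R_k/\fm^{km}R_k$, and $V_m\leq m^nV_1$. This gives (a). A nonzero section of $jL_1$ has multiplicity at most $Cj$ at every point. By Izumi's inequality $v\leq A_Y(v)\operatorname{mult}$ \cite{JM}, it has value at most $C'jA(v)$. Suppose $j\leq k$ and $C'jA(v)<ks$. Multiplication by a section of $kL_m-jL_1$ of value zero then injects $H^0(jL_1)$ into $H^0(kL_m)/\{v\geq ks\}$. This gives (b).
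\end{proof}

\subsection{Proof of Theorem \ref{T-main} (1)}

\begin{proof}
Fix $v\in\cV$ and put $A=A(v)$. On a log resolution choose a polydisc $D=\{|y_i|<1\}$, centered at a point over $o$ and relatively compact in a chart over $U$, with two properties. The valuation $v$ is monomial in $y_1,\dots,y_l$ with weights $\alpha_i>0$, and $e^{-\chi_1}$ is comparable to $\prod_{i\leq l}|y_i|^{2a_i-2}d\lambda$. Then $a_i>0$ and $A=\sum a_i\alpha_i$.

Let $G=\max_{i\leq l}\alpha_i^{-1}\log|y_i|^2$. For a psh metric $\psi$ and $s>0$, write $v(\psi)\geq s$ if $\psi\leq sG+O(1)$ on $D$. For $\psi=k^{-1}\log|\sigma|^2$ this means $v(\sigma)\geq ks$. The maximum principle along the curves $\tau\mapsto(e^{-\alpha_i\tau}y_i)$ improves it to
\begin{equation}\label{E-schwarz}
\psi\leq\sup_D\psi+sG\quad\text{on }D.
\end{equation}
So the condition is preserved by regularized suprema of families that are locally bounded above. Let $\psi_s$ be the largest psh metric on $X_U$ with $\psi_s\leq\phi$ and $v(\psi_s)\geq s$, or $-\infty$ if there is none, and let $\psi_0=\phi$. Lemma \ref{L-mass} below shows that
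\begin{equation}\label{E-mass}
\omega^n\{\psi_s<\phi\}\leq\vol_v(s).
\end{equation}

For $S>0$ and $t\geq0$ put
\[
\phi_t=\phi_t^S=\Big(\sup_{0\leq s\leq S}(\psi_s+ts)\Big)^*,\qquad u_S=\lim_{t\downarrow0}\frac{\phi_t-\phi}{t}\in[0,S].
\]
This ray starts at $\phi$, is convex and $S$-Lipschitz in $t$, and satisfies the hypothesis of Proposition \ref{P-convex}. By \eqref{E-schwarz}, $\phi_t\leq\sup_D\phi$ on the polydisc $\{G<-t\}$. The mean value inequality there gives
\[
\int|f|^2e^{-\phi_t}\geq C^{-1}e^{-At}|f(o)|^2
\]
for holomorphic $f$. Thus $\cF(\phi_t)\leq At+C$, and convexity yields $\cF(\phi_t)\leq\cF(\phi)+At$. Equivalently,
\begin{equation}\label{E-star}
\int|f/f_\phi|^2e^{-(\phi_t-\phi-At)}d\mu\geq1\qquad\text{whenever }f(o)=1.
\end{equation}
Taking $f=f_\phi$ and differentiating at $t=0$ gives $\int u_S\,d\mu\leq A$. For $s\leq S$ we have $u_S\geq s$ on $\{\psi_s=\phi\}$, so \eqref{E-mass} gives
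\begin{equation}\label{E-uS}
\omega^n\{u_S<s\}\leq\vol_v(s).
\end{equation}

Let $u$ be the increasing limit of $u_S$ as $S\to\infty$. Then
\begin{equation}\label{E-two}
\int u\,d\mu\leq A,\qquad I:=\int e^{-u}\omega^n=\int_0^\infty e^{-s}\omega^n\{u<s\}\,ds\leq e^{-A}\W(v).
\end{equation}
Since $-h\leq u+e^{-h-u}$, the negative part of $h$ is $\mu$-integrable. By Jensen's inequality,
\begin{equation}\label{E-jensen}
H(\phi)+\int u\,d\mu\geq-\log\int e^{-h-u}d\mu=-\log I.
\end{equation}
Hence $H(\phi)\geq-\log\W(v)$ for every $v\in\cV$.
\end{proof}

\begin{lem}\label{L-mass}
The estimate \eqref{E-mass} holds for every psh metric $\phi$.
\end{lem}

\begin{proof}
Add to $\chi_1$ a rapidly growing smooth psh exhaustion of $U$, to get a metric $\chi'\geq\phi$. As $\e\downarrow0$, the metrics $(1-\e)\phi+\e\chi'$ decrease to $\phi$, their envelopes decrease to $\psi_s$, and their volume forms dominate $(1-\e)^n\omega^n$. By Fatou's lemma we may therefore assume that $\omega$ dominates a K\"ahler form on $\Omega$.

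Consider the holomorphic sections of $kL$ over $X_U$ with $\int|\sigma|^2e^{-k\phi-\chi_1}<\infty$, and the closed subspace $\{v\geq ks\}$. Let $B_k$ and $B_k'$ be the sums $\sum|\sigma_i|^2$ over orthonormal bases of these two spaces. Modulo any power of $\fm$ a holomorphic section agrees with an algebraic one. Therefore
\begin{equation}\label{E-codim}
\int(B_k-B_k')e^{-k\phi-\chi_1}\leq\dim\big(R_k/\{v\geq ks\}\big).
\end{equation}
By the mean value inequality and \eqref{E-schwarz}, the decreasing limit of $(\sup_{k\geq j}k^{-1}\log B_k')^*$ is at most $\phi$ and has $v\geq s$. So it is at most $\psi_s$, and $B_k'e^{-k\phi}\to0$ on $\{\psi_s<\phi\}$. By \eqref{E-codim} and Fatou's lemma, it remains to show that
\begin{equation}\label{E-peak}
\liminf_{k\to\infty}\,n!\,k^{-n}B_ke^{-k\phi-\chi_1}\geq\omega^n\quad\text{almost everywhere.}
\end{equation}

Let $x\in\Omega\setminus\Delta$ be a Lebesgue point of the matrix-valued measure $\omega$. Choose coordinates $\zeta$ centered at $x$ in which its density at $x$ is $dd^c|\zeta|^2$, and write $e^{-\chi_1}=\kappa\,d\lambda$ at $x$. The currents $dd^c(k\phi(\zeta/\sqrt k))$ converge weakly to $dd^c|\zeta|^2$. So, given $R>2$, there are holomorphic $g_k$ on $\{|\zeta|<2R\}$ such that
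\[
p_k:=k\phi(\zeta/\sqrt k)-2\Re g_k\longrightarrow|\zeta|^2\quad\text{in }L^1_{loc}.
\]
By Hartogs' lemma, the $p_k$ are locally uniformly bounded above and $\limsup p_k(0)\leq0$. By the semicontinuity theorem of \cite{DK}, $e^{-p_k}\to e^{-|\zeta|^2}$ in $L^1_{loc}$.

Let $\vartheta(\zeta)$ be a cut-off supported in $\{|\zeta|<R\}$, equal to $1$ on $\{|\zeta|<R/2\}$, with gradient $O(1/R)$. Scaled back, $\vartheta e^{g_k}$ is a section of squared norm at most $(\pi^n+o(1))\kappa k^{-n}$. The curvature of the weight is at least $k$ times a fixed K\"ahler form. Hence H\"ormander's estimate \cite{Hor,Dem} on $\Omega$ makes this section holomorphic by a correction $\beta$ with $\|\beta\|^2\leq CR^{-2}k^{-n}$ for large $k$, where $C$ is independent of $R$. As $\beta$ is holomorphic on $\{|\zeta|<1\}$, we have $|\beta e^{-g_k}|(0)\leq C/R$. Thus
\[
\liminf k^{-n}\kappa B_ke^{-k\phi}(x)\geq\pi^{-n}(1-C/R).
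\]
Since $(dd^c|\zeta|^2)^n=n!\,\pi^{-n}d\lambda$, letting $R\to\infty$ proves \eqref{E-peak}.
\end{proof}

\subsection{Proof of Theorem \ref{T-main} (2)}

\begin{proof}
If $H(\phi)<\infty$, then $\int e^h\omega^n=1$, and integrating \eqref{E-DH} against $e^{-s}ds$ gives $e^{-H}=\W$.

Conversely, suppose $H(\phi)=-\log\W$, and take $v=v_0$ above. Then \eqref{E-two} and \eqref{E-jensen} are equalities. Hence
\[
w:=u-A=H-h,\qquad\omega^n=Ie^u\mu,
\]
and \eqref{E-DH} holds. Since $u_S\leq u$, \eqref{E-uS} forces $u_S=\min(u,S)$ almost everywhere. Proposition \ref{P-vol}(a) gives $\int e^{u/2}d\mu<\infty$.

Let $\Omega$ be a Stein chart with the zeros of $f_\phi$ removed. Write $\mu=e^{-\varphi}d\lambda$ there, so that $\varphi$ is psh. Let $\|\cdot\|$ be the norm of $L^2(\Omega,\mu)$, and let $g$ be the orthogonal projection of $w$ to the holomorphic functions. As $\int g\,d\mu=\int w\,d\mu=0$, the function $gf_\phi$ vanishes at $o$ by \eqref{E-rep}.

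\emph{Step 1: the second variation.} Let $S\to\infty$ with $t=S^{-2}$, and write
\[
\eta:=\phi^S_t-\phi-At=t(u_S-A)+\tfrac12t^2c_S,\qquad 0\leq\tfrac12tc_S\leq S.
\]
Then $\eta\to0$ uniformly, and $\int(u_S-A)\,d\mu=O(e^{-S/2})=o(t)$. So
\[
\int e^{-\eta}d\mu=1+\frac{t^2}2\Big(\|w\|^2+o(1)-(1+o(1))\int c_S\,d\mu\Big).
\]
By \eqref{E-star} with $f=f_\phi$, the integrals $\int c_S\,d\mu$ are bounded. Therefore $\|tc_S\|^2=O(tS)$, and $\eta/t\to w$ in $L^2(\mu)$. Now use \eqref{E-star} with $f=(1+tg)f_\phi$. The two new terms are
\[
2t\Re\int g(e^{-\eta}-1)\,d\mu+t^2\int|g|^2e^{-\eta}d\mu=-t^2\|g\|^2+o(t^2).
\]
Thus $\limsup\int c_S\,d\mu\leq\|w\|^2-2\|g\|^2$. Let the measure $c$ be a weak limit of $c_S\,d\lambda$ on $\Omega$. Since $e^{-\varphi}$ is lower semicontinuous,
\begin{equation}\label{E-c}
\int e^{-\varphi}dc\leq\|w-g\|^2-\|g\|^2.
\end{equation}

The path $\varphi_\rho=\varphi+\phi^S_\rho-\phi$ is jointly psh. So for each $b\in\C^n$,
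\[
\ddot\varphi_\rho+2\Re\sum b^i\p_i\dot\varphi_\rho+\sum b^i\bar b^k\p_i\p_{\bar k}\varphi_\rho\geq0.
\]
Integrate this against $2t^{-2}(t-\rho)\,d\rho$ on $(0,t)$. The mean of $\ddot\varphi_\rho$ is $c_S$. The mean of $\dot\varphi_\rho$ lies between $u_S$ and $u_S+tc_S$, and that of $\varphi_\rho$ lies between $\varphi$ and $\varphi+St$. In the limit, as distributions,
\begin{equation}\label{E-matrix}
c+2\Re\sum b^iw_i+\sum\varphi_{i\bar k}b^i\bar b^k\geq0.
\end{equation}

\emph{Step 2: the vector field.} Exhaust $\Omega$ by smooth strictly pseudoconvex domains $\Omega_j\Subset\Omega$. Let $\varphi_j,w_j,c_j$ be the convolutions of $\varphi,w,c$ with a radial mollifier of radius $\e_j\downarrow0$. They satisfy \eqref{E-matrix} pointwise on $\overline\Omega_j$, and $\varphi_j\downarrow\varphi$. Let $\|\cdot\|_j$ be the norm of $L^2(\Omega_j,e^{-\varphi_j})$. By Lemma \ref{L-conv} below, applied to $w^2d\lambda$ and to $c$, we can choose $\e_j$ so that $\|w_j\|_j$ is bounded and
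\[
\int_{\Omega_j}c_je^{-\varphi_j}\leq\int e^{-\varphi}dc+o(1).
\]

Decompose $w_j=g_j+e_j$ orthogonally, with $g_j$ holomorphic. Then $e_j=\bar\p^*(\sum\xi_j^id\bar y_i)$ for a $\bar\p$-closed form. Put $Q_j=\int_{\Omega_j}\sum(\varphi_j)_{i\bar k}\xi_j^i\bar\xi_j^ke^{-\varphi_j}$. The definition of $\bar\p^*$ and the Morrey-Kohn-H\"ormander inequality \cite{Hor} give
\begin{equation}\label{E-MKH}
e_je^{-\varphi_j}=-\sum\p_i(\xi_j^ie^{-\varphi_j}),\qquad Q_j+\|\bar\p\xi_j\|_j^2\leq\|e_j\|_j^2,
\end{equation}
where $\bar\p\xi_j$ is taken componentwise. On the other hand, \eqref{E-matrix} with $b=-\xi_j$ gives
\[
2\|e_j\|_j^2=2\Re\int_{\Omega_j}\xi_j(w_j)e^{-\varphi_j}\leq\int_{\Omega_j}c_je^{-\varphi_j}+Q_j.
\]
Combining these with \eqref{E-c},
\[
\|e_j\|_j^2+\|\bar\p\xi_j\|_j^2\leq\|w-g\|^2-\|g\|^2+o(1).
\]
A subsequence of $g_j$ converges locally uniformly to a holomorphic $g'\in L^2(\mu)$. Fatou's lemma gives
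\[
\liminf\|e_j\|_j^2\geq\|w-g'\|^2=\|w-g\|^2+\|g-g'\|^2.
\]
Hence $g=g'=0$ and $\|\bar\p\xi_j\|_j\to0$.

We have $\omega^n\geq I\mu$, and $\det^{1/n}$ is concave. So $\det((\varphi_j)_{i\bar k})$ has a uniform positive lower bound on each ball $B\Subset\Omega$. H\"older's inequality then gives
\[
\int_B|\xi_j|^{2/n}\leq CQ_j^{1/n}\Big(\int_B\sum_i(\varphi_j)_{i\bar i}\Big)^{(n-1)/n}\leq C.
\]
By H\"ormander's estimate on $B$, $\xi_j$ differs from a holomorphic field by a term tending to zero in $L^2(B,e^{-\varphi_j})$. These holomorphic fields are bounded in $L^{2/n}$, so they form a normal family. Thus a subsequence of $\xi_j$ converges to a holomorphic field $\xi$ on $\Omega$, with $\xi_je^{-\varphi_j}\to\xi e^{-\varphi}$ in $L^1_{loc}$.

Also $e_je^{-\varphi_j}\to we^{-\varphi}$ almost everywhere, and this sequence is uniformly integrable by Cauchy-Schwarz. Passing to the limit in \eqref{E-MKH} gives \eqref{E-sol} on $\Omega$. Since $\omega^n>0$ almost everywhere, \eqref{E-grad} determines $\xi$. So the fields from different charts patch together, and $\phi$ is a soliton.

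\emph{Step 3: complete metrics.} Let $X$ be smooth, $\Delta=0$, and let $\phi$ be a soliton with $\omega$ a complete K\"ahler metric on $X$. We must show that equality holds.

First, $f_\phi$ has no zeros. Near a general point of its zero set $\{y=0\}$, \eqref{E-grad} would give $\xi=\beta/\bar y+O(1)$ with $\beta$ smooth and nonzero. Then $y\xi$ would be bounded and holomorphic with no continuous extension, which is impossible. So $\omega$ is a complete gradient shrinker with potential $w=H-h$, and \eqref{E-sol} reads $\Delta_\omega w-|\nabla^{1,0}w|^2+w=0$.

We use \cite[Section 3 and Proposition 5.9]{SZ}. The function $w$ is proper with compact critical set. The complex manifold $X$ has the structure of a $\xi$-equivariant Fano fibration over an affine cone $Z'$, on which $\xi$ has positive weights. Moreover
\begin{equation}\label{E-char}
e^{-H(\phi)}=\int e^{-w}\omega^n=\lim_{k\to\infty}\frac{n!}{k^n}\sum e^{-\gamma/k},
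\end{equation}
where $\gamma$ runs over the weights of $\xi$ on the algebraic sections of $-kK_X$.

Both $Z$ and $Z'$ are the Remmert reduction of $X$. A function $F$ of positive weight lies in $L^2(\mu)$. Indeed, it grows at a fixed exponential rate along the gradient flow of $w$, while by \eqref{E-sol} $\mu$ decays at the rate $w$, which tends to infinity. By \eqref{E-rep} and the invariance of $\mu$ under $\operatorname{Im}\xi$, we get $F(o)=\int F\,d\mu=0$. So $o$ is the vertex of $Z'$.

At a minimum point of $w$ take algebraic coordinates with $\xi=\sum\alpha_iy_i\p_i$ and $\alpha_i\geq0$. Let $v$ be the monomial valuation with these weights. A section of weight $\gamma$ has value $\gamma+kA(v)$. So \eqref{E-char} and Fatou's lemma give $\W(v)\leq e^{-H(\phi)}$ for the germ $X\to Z'\ni o$. By (1) for that germ, $\phi$ minimizes $H$ among admissible metrics on $X$. The functional $H$ does not depend on the algebraic structure. Hence $H(\phi)=-\log\W$ by (1) and by (3), which is proved independently below.
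\end{proof}

\begin{lem}\label{L-conv}
Let $\nu$ be a positive measure on $\Omega$ with $\int e^{-\varphi}d\nu<\infty$, and let $\rho_\e$ be a radial mollifier of radius $\e$. For $\Omega'\Subset\Omega$,
\[
\limsup_{\e\to0}\int_{\Omega'}(\nu*\rho_\e)\,e^{-\varphi*\rho_\e}d\lambda\leq\int_\Omega e^{-\varphi}d\nu.
\]
\end{lem}

\begin{proof}
Let $\delta_\e(x)=\sup_{B(x,4\e)}\varphi-\sup_{B(x,\e)}\varphi$. These suprema are convex in $\log\e$. So $\delta_\e$ is locally bounded and decreases as $\e\downarrow0$, with limit zero where $\varphi>-\infty$.

Let $x'$ be a maximum point of $\varphi$ on $\overline B(x,\e)$. The mean of $\sup_{B(x,4\e)}\varphi-\varphi\geq0$ over $B(x',3\e)\supset B(x,2\e)$ is at most $\delta_\e(x)$. Hence $\varphi*\rho_\e\geq\varphi(x)-C\delta_\e(x)$ on $B(x,\e)$. By Fubini's theorem, the integral on the left is at most $\int e^{-\varphi+C\delta_\e}d\nu$ over a fixed compact set. Dominated convergence finishes the proof.
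\end{proof}

\subsection{Proof of Theorem \ref{T-main} (3)}

We work on $Y$. Fix $m\geq1$, and put $\theta=dd^c\chi_m$ and $\MA(a)=(\theta+dd^ca)^n$. Let $E$ be the primitive of $\MA$ with $E(0)=0$. Let $P(a,b)$ be the largest $\theta$-psh function below $\min(a,b)$. For bounded $\theta$-psh functions $a,b$ and $P=P(a,b)$ we have \cite{BEGZ,DDL1}
\begin{equation}\label{E-facts}
\begin{gathered}
E(a)-E(b)\leq\int(a-b)\MA(b),\\
\MA(P)\leq1_{\{P=a\}}\MA(a)+1_{\{P=b\}}\MA(b).
\end{gathered}
\end{equation}
Put $d(a,b)=E(a)-E(P(a,b))\geq0$. It satisfies the triangle inequality, because $2d(a,b)=d_1(a,b)+E(a)-E(b)$ and $d_1$ is a metric \cite{DDL2}. By \eqref{E-facts},
\begin{equation}\label{E-d}
d(a,b)\leq\int(a-P)\MA(P)\leq\int(a-b)_+\MA(b).
\end{equation}

If $\dim Z>0$, choose $p$ so that $|z|^{-2p}e^{-\chi_1}$ is not integrable near $\varpi^{-1}(o)$; otherwise put $p=0$. Choose an integer $q\geq p+1$ so that $\chi:=\chi_{m+q}$ has $\int e^{-\chi}<\infty$. Each bounded $\theta$-psh function $\varphi$ descends to $X$ and gives an admissible metric $\chi+\varphi$. We write $\cF(\varphi)=\cF(\chi+\varphi)$.

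\begin{proof}[Proof of Theorem \ref{T-main} (3)]
Let $c$ be a real number with $c>-\inf_\cH H$. Lemma \ref{L-flow} produces bounded $\theta$-psh functions $\Phi_T$, $T=1,2,\dots$, such that
\begin{equation}\label{E-path}
\cF(\Phi_T)\leq cT+C,\qquad\int_\R e^{-s}\,d(0,\Phi_T-sT)\,ds\leq T.
\end{equation}
Let $\W_m$ be the infimum of $\W_m(v)$ over divisorial valuations centered at closed points of $\varpi^{-1}(o)$. Lemma \ref{L-val} deduces from \eqref{E-path} that $e^c\geq\W_m$. This holds for all $m$, and $\liminf\W_m\geq\W$ by Lemma \ref{L-local}. Hence $\inf_\cH H\leq-\log\W$. The opposite inequality is (1).
\end{proof}

\begin{lem}\label{L-flow}
There are functions $\Phi_T$ satisfying \eqref{E-path}.
\end{lem}

\begin{proof}
Choose $\e\in(0,1)$ with $-H-\log(1-\e)\leq c$ on $\cH$. By \eqref{E-snc}, the space $\cA$ of holomorphic functions in $L^2(e^{-\chi})$ is the space of sections of a line bundle on $Y$. So it has finite dimension $\ell$, and it contains $1$. Let $\mu_\varphi$ be the measure \eqref{E-H} of $\chi+\varphi$. Let $\beta_\varphi=\ell^{-1}\sum|f_i|^2e^{-\chi-\varphi}$, for a basis of $\cA$ orthonormal in $L^2(e^{-\chi-\varphi})$. The probability measure
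\[
\nu_\varphi=(1-\e)\mu_\varphi+\e\beta_\varphi
\]
has density in $L^{1+\delta}(Y)$ for some $\delta>0$. We claim that
\begin{equation}\label{E-lip}
|\log(\nu_\varphi/\nu_{\varphi'})|\leq C\|\varphi-\varphi'\|_\infty.
\end{equation}
Differentiate along an affine path with $|\dot\varphi|\leq1$. The extremal characterization of $\beta$ gives $|\dot\beta|\leq2\beta$. If $K\in\cA$ represents evaluation at $o$, then $\dot K$ is the projection of $\dot\varphi K$, so $\|\dot K\|\leq\|K\|$. From $\mu=|K|^2e^{-\chi-\varphi}/K(o)$ we get $|\dot\mu|\leq4\ell\beta$. Hence $|\dot\nu|\leq(4\ell+2)\e^{-1}\nu$, which proves \eqref{E-lip}.

By \cite{EGZ,BEGZ}, the following equations with $L^{1+\delta}$ densities have bounded solutions. Let $\varphi_0\geq0$ solve $\MA(\varphi_0)=V_m\nu_0$, where $\nu_0$ corresponds to $\varphi=0$. For $\tau=T/J$ and $j=1,\dots,J$, solve
\begin{equation}\label{E-step}
\MA(\varphi_j)=e^{g_j}\nu_{\varphi_{j-1}},\qquad g_j=(\varphi_j-\varphi_{j-1})/\tau.
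\end{equation}
Each density has the form $e^{\psi^+-\psi^-}$, with $\psi^\pm$ quasi-psh and $e^{-\psi^-}\in L^{1+\delta}$. By \cite[Appendix B]{BBEGZ}, the Laplacian of the solution is locally $O(e^{-\psi^-})$ on the ample locus of $L_m$, which contains $X_{reg}\setminus\Delta$. On $X_{reg}\setminus\Delta$ the functions $\psi^\pm$ are locally bounded. So the Evans-Krylov and Schauder estimates give $\chi+\varphi_j\in\cH$ inductively.

Put $g_j'=\log(\MA(\varphi_j)/\nu_{\varphi_j})$. The functions $\varphi_{j-1}\pm\tau\|g'_{j-1}\|_\infty$ are a supersolution and a subsolution of \eqref{E-step}. So $\|g_j\|_\infty\leq\|g'_{j-1}\|_\infty$ by the comparison principle. By \eqref{E-lip}, $g_0'$ is bounded and $\|g_j'-g_j\|_\infty\leq C\tau\|g_j\|_\infty$. Hence $\|g_j\|_\infty\leq Ce^{CT}$, independently of $J$.

The volume form of $\chi+\varphi_j$ dominates $\MA(\varphi_j)\geq(1-\e)e^{g_j'}\mu_{\varphi_j}$. Therefore
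\[
\int g_j\,d\mu_{\varphi_j}\leq-H(\chi+\varphi_j)-\log(1-\e)+O_T(\tau)\leq c+O_T(\tau).
\]
Testing $\cF(\varphi_{j-1})$ with the extremal function of $\varphi_j$ gives
\[
\cF(\varphi_j)-\cF(\varphi_{j-1})\leq\log\int e^{\tau g_j}d\mu_{\varphi_j}\leq c\tau+O_T(\tau^2).
\]
For large $J$, the function $\Phi_T=\varphi_J$ thus has $\cF(\Phi_T)\leq cT+\cF(\varphi_0)+1$. Since $d(0,\varphi_0)=0$, the triangle inequality and \eqref{E-d} give
\[
d(0,\Phi_T-sT)\leq\tau\sum_j\int(s-g_j)_+\MA(\varphi_j).
\]
Finally, $\int_\R e^{-s}(s-g)_+\,ds=e^{-g}$ and $\int e^{-g_j}\MA(\varphi_j)=1$. This proves \eqref{E-path}.
\end{proof}

\begin{lem}\label{L-val}
The estimates \eqref{E-path} imply $e^c\geq\W_m$.
\end{lem}

\begin{proof}
\emph{Step 1: a limiting test curve.} Put $\psi^T_s=P(0,\Phi_T-sT)$, which is concave and nonincreasing in $s$. Put $D_T(s)=-E(\psi_s^T)=d(0,\Phi_T-sT)$ and $M_T(s)=\theta^n\{\psi_s^T<0\}$. By \eqref{E-facts}, the measure $\MA(\psi_s^T)$ gives mass at least $M_T(s)$ to $\{\psi^T_s=\Phi_T-sT\}$. On that set $\psi^T_s-\psi^T_{s+\delta}\geq\delta T$ for $\delta>0$. So
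\[
D_T(s+\delta)-D_T(s)\geq\int(\psi_s^T-\psi^T_{s+\delta})\MA(\psi_s^T)\geq\delta TM_T(s).
\]
Thus $D_T(s)\geq T\int_{-\infty}^sM_T$. From \eqref{E-path} we obtain $\int e^{-s}M_T\,ds\leq1$ and, by monotonicity, $D_T(s)\leq Te^s$.

Pass to a subsequence so that, for each rational $s$, $\psi_s^T$ converges in $L^1$ and almost everywhere to a $\theta$-psh function $\psi_s$, or uniformly to $\psi_s=-\infty$. The function $M=\liminf M_T$ is nondecreasing, and
\begin{equation}\label{E-M}
\int_\R e^{-s}M(s)\,ds\leq1,\qquad M(s)\leq e^s.
\end{equation}
For divisorial $v=a\operatorname{ord}_\Gamma\in\cV$, let $v(\psi_s)$ be $a$ times the generic Lelong number along $\Gamma$, normalized by $v(\log|g|^2)=v(g)$. It is convex and nondecreasing in $s$.

Suppose $\psi_s\not\equiv-\infty$. On $\{\psi_s=0\}$ the non-pluripolar measure $\MA(\psi_s)$ equals $\theta^n$ \cite{DT}. Its total mass is at most the volume of $L_m-a^{-1}v(\psi_s)\Gamma$ \cite{BEGZ}. With Fatou's lemma this gives
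\begin{equation}\label{E-volM}
\vol_{v,m}(v(\psi_s))\leq\theta^n\{\psi_s<0\}\leq M(s).
\end{equation}

\emph{Step 2: if $s>c$ is rational, then $e^{-\chi-\psi_s}$ is not integrable near $\varpi^{-1}(o)$.} Suppose it is. We first find $F\in\cA$ with $F(o)=1$ and $\int|F|^2e^{-\chi-\psi_s}<\infty$. If $Z$ is a point, take $F=1$. Otherwise let $\vartheta(z)$ be a cut-off of small support, equal to $1$ near $o$. The weight $\chi_{m+1}+\psi_s+p\log|z|^2$ has curvature at least $dd^c\log(1+|z|^2)$, and $\bar\p\vartheta$ is bounded with respect to this form. So the $L^2$ estimate of \cite{Dem} solves $\bar\p\beta=\bar\p\vartheta$ with $\beta$ square integrable for this weight. The choice of $p$ forces $\beta(o)=0$, and $F=\vartheta-\beta$ works.

Let $\gamma_t^T$, $0\leq t\leq T$, be the bounded geodesic from $0$ to $\psi_s^T$. Then $\psi_s^T\leq\gamma_t^T\leq0$. Along it $E$ is affine, and $\cF$ is convex by Proposition \ref{P-convex}. Since $\cF(\psi_s^T)\leq\cF(\Phi_T)-sT$, we get
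\[
E(\gamma_t^T)\geq-te^s,\qquad\cF(\gamma_t^T)\leq C-(s-c)t.
\]
Fix $t$. The set $\{\gamma\leq0:E(\gamma)\geq-te^s\}$ is compact in $L^1$, and on it $e^{-\gamma}$ is bounded in every $L^k$ with $k<\infty$ \cite[Section 1]{BBEGZ}. So along a subsequence $\gamma_t^T\to\gamma_t\geq\psi_s$, and
\[
\int|F|^2e^{-\chi-\psi_s}\geq\int|F|^2e^{-\chi-\gamma_t}=\lim_T\int|F|^2e^{-\chi-\gamma_t^T}\geq e^{(s-c)t-C}.
\]
This is impossible for large $t$.

\emph{Step 3: the valuation.} Take rationals $c<s_1<s_0$. It suffices to show $e^{s_0}\geq\W_m$. Scaling a valuation to zero shows that $\W_m\leq V_m$. If $\psi_s\equiv-\infty$ for all rational $s>s_0$, then $M=V_m$ on $(s_0,\infty)$, and \eqref{E-M} gives $e^{s_0}\geq V_m$. So assume that $\psi_s\not\equiv-\infty$ for some $s>s_0$.

We use the criterion of \cite[Theorem 5.5]{BFJ}: if $|g|^2e^{-\psi}$ is not integrable at a point $y$ of $Y$, with $g$ holomorphic and $\psi$ psh, then
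\[
\sup_v\frac{v(\psi)}{v(g)+A_Y(v)}\geq1,
\]
where $v$ runs over divisorial valuations centered at $y$. Take a point $y$ given by Step 2 for $s_1$. With the $b_i$ of \eqref{E-snc}, put $g=\prod y_i^{\lceil b_i\rceil}$ and $\psi'=\sum(\lceil b_i\rceil-b_i)\log|y_i|^2$, and apply the criterion to $\psi=\psi_{s_1}+\psi'$. We have $A(v)=A_Y(v)+v(g)-v(\psi')$ and $v(g)+A_Y(v)\leq CA(v)$. So for every $\delta>0$ there is a divisorial $v$ centered at $y$ with
\[
v(\psi_{s_1})\geq(1-\delta)A(v).
\]

Fix a rational $s_2<s_1$ with $e^{s_2}<2^{-n}c_0$. By \eqref{E-M}, \eqref{E-volM} and Proposition \ref{P-vol}(b), $v(\psi_{s_2})\leq A(v)/2$. If $\delta$ is small in terms of $s_0,s_1,s_2$, convexity now gives $v(\psi_{s_0})\geq A(v)$. It also shows that a supporting line of $s\mapsto v(\psi_s)$ at $s_0$ has positive slope. Rescale $v$ to make this slope one. Then
\[
v(\psi_s)\geq A(v)+s-s_0\quad\text{for all rational }s.
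\]
By \eqref{E-volM} and monotonicity, $M(s)\geq\vol_{v,m}(A(v)+s-s_0)$ for almost all $s$. (Where $\psi_s\equiv-\infty$ we have $M(s)=V_m$.) Inserting this into \eqref{E-M} gives $e^{-s_0}\W_m(v)\leq1$.
\end{proof}

\begin{lem}\label{L-local}
We have $\liminf_{m\to\infty}\W_m\geq\W$.
\end{lem}

\begin{proof}
By Proposition \ref{P-vol}(a), the $\W_m$ are bounded. Take $v$ divisorial, centered at a closed point $x\in\varpi^{-1}(o)$, with $\W_m(v)\leq\W_m+1/m$. By Proposition \ref{P-vol}(b), $A(v)$ is bounded independently of $m$.

Fix an integer $\kappa\geq1$. Consider the graded sequences of $\fm_x$-primary ideals
\[
\mathfrak a_k=\{v\geq k\},\qquad\mathfrak b_k=\fm_x^{\kappa k},\qquad\mathfrak c_k=\sum_{i=0}^k\mathfrak a_i\cap\mathfrak b_{k-i}.
\]
The summation inequality of Xu-Zhuang \cite[Theorem 3.11]{XZ} states that $\lct(\mathfrak c_\bullet)\leq\lct(\mathfrak a_\bullet)+\lct(\mathfrak b_\bullet)$. The right side is at most $A(v)+C/\kappa$. Here $C$ is independent of $x$, as one sees by blowing up a point of $Y$ over $x$.

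By \cite{Xu}, $\lct(\mathfrak c_\bullet)$ is computed by a quasi-monomial valuation $v'$. Normalize it by $v'(\mathfrak c_\bullet)=1$. Then
\[
A(v')\leq A(v)+C/\kappa,\qquad v'\geq v\text{ on }\mathcal O_{X,x},\qquad v'(\fm)\geq1/\kappa.
\]
By Proposition \ref{P-vol}(a), $\vol_{v'}(s)=\vol_{v',m}(s)\leq\vol_{v,m}(s)$ for $s\leq m/\kappa$. Hence
\[
\W\leq\W(v')\leq e^{C/\kappa}\Big(\W_m+\frac1m+C\int_{m/\kappa}^\infty e^{-s}(1+\kappa s)^n\,ds\Big).
\]
Let $m\to\infty$, and then $\kappa\to\infty$.
\end{proof}

\section{Normalized volume and $H$-functional}

We now take $X=Z$, the extreme opposite to a Fano manifold. The normalized volume \cite{Li} of a klt singularity is $\widehat\vol(o,X,\Delta)=\inf_vA(v)^n\vol(v)$, and it is computed by a quasi-monomial valuation \cite{Xu}. The following formula requires neither an isolated singularity nor a torus action.

\begin{cor}
For every closed point $o$ of an affine klt pair $(X,\Delta)$ of dimension $n$,
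\[
\widehat\vol(o,X,\Delta)=\frac{n^n}{n!\,e^n}\,\sup_{\phi\in\cH}e^{-H(\phi)}.
\]
\end{cor}

\begin{proof}
Here $\vol_v(s)=\vol(v)s^n$, so $\W(av)=n!\,a^{-n}e^{aA(v)}\vol(v)$ for $a>0$. The minimum is at $a=n/A(v)$ and equals $n!\,e^nn^{-n}A(v)^n\vol(v)$. Apply Theorem \ref{T-main} (3).
\end{proof}

At a smooth point the theorem bounds the entropy of weighted Bergman kernels. This is a complex counterpart of the inverse logarithmic Sobolev inequality of Artstein-Avidan, Klartag, Sch\"utt and Werner \cite{AKSW}.

\begin{cor}
Let $\phi$ be psh on a pseudoconvex domain $U\subset\C^n$, let $K$ be the Bergman kernel of $e^{-\phi}d\lambda$, and suppose $K(o,o)>0$. Then the probability density $\varrho=|K(\cdot,o)|^2e^{-\phi}/K(o,o)$ satisfies
\[
\int_U\varrho\,\log\frac{\det(\phi_{i\bar k})}{\varrho}\,d\lambda\leq n\log(\pi e).
\]
Equality holds for $\phi=|z|^2$ on $\C^n$.
\end{cor}

\begin{proof}
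We have $\omega^n=n!\,\pi^{-n}\det(\phi_{i\bar k})\,d\lambda$ and $\W(\operatorname{ord}_o)=n!\,e^n$. Apply Theorem \ref{T-main} (1). For $\phi=|z|^2$ we have $\varrho=\pi^{-n}e^{-|z-o|^2}$, and equality is a direct computation.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AKSW} S. Artstein-Avidan, B. Klartag, C. Sch\"utt, E. Werner, \emph{Functional affine-isoperimetry and an inverse logarithmic Sobolev inequality}, J. Funct. Anal. 262 (2012).
\bibitem{Ber} R. Berman, \emph{Bergman kernels and equilibrium measures for line bundles over projective manifolds}, Amer. J. Math. 131 (2009).
\bibitem{BBEGZ} R. Berman, S. Boucksom, P. Eyssidieux, V. Guedj, A. Zeriahi, \emph{K\"ahler-Einstein metrics and the K\"ahler-Ricci flow on log Fano varieties}, J. Reine Angew. Math. 751 (2019).
\bibitem{B06} B. Berndtsson, \emph{Subharmonicity properties of the Bergman kernel and some other functions associated to pseudoconvex domains}, Ann. Inst. Fourier 56 (2006).
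\bibitem{B15} B. Berndtsson, \emph{A Brunn-Minkowski type inequality for Fano manifolds and some uniqueness theorems in K\"ahler geometry}, Invent. Math. 200 (2015).
\bibitem{BL} B. Berndtsson, L. Lempert, \emph{A proof of the Ohsawa-Takegoshi theorem with sharp estimates}, J. Math. Soc. Japan 68 (2016).
\bibitem{Blo} Z. B\l ocki, \emph{Suita conjecture and the Ohsawa-Takegoshi extension theorem}, Invent. Math. 193 (2013).
\bibitem{BLXZ} H. Blum, Y. Liu, C. Xu, Z. Zhuang, \emph{The existence of the K\"ahler-Ricci soliton degeneration}, Forum Math. Pi 11 (2023).
\bibitem{BEGZ} S. Boucksom, P. Eyssidieux, V. Guedj, A. Zeriahi, \emph{Monge-Amp\`ere equations in big cohomology classes}, Acta Math. 205 (2010).
\bibitem{BFJ} S. Boucksom, C. Favre, M. Jonsson, \emph{Valuations and plurisubharmonic singularities}, Publ. RIMS 44 (2008).
\bibitem{DDL1} T. Darvas, E. Di Nezza, C. H. Lu, \emph{Monotonicity of nonpluripolar products and complex Monge-Amp\`ere equations with prescribed singularity}, Anal. PDE 11 (2018).
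\bibitem{DDL2} T. Darvas, E. Di Nezza, C. H. Lu, \emph{$L^1$ metric geometry of big cohomology classes}, Ann. Inst. Fourier 68 (2018).
\bibitem{DZ} T. Darvas, K. Zhang, \emph{Twisted K\"ahler-Einstein metrics in big classes}, Comm. Pure Appl. Math. 77 (2024).
\bibitem{Dem} J.-P. Demailly, \emph{Estimations $L^2$ pour l'op\'erateur $\bar\partial$ d'un fibr\'e vectoriel holomorphe semi-positif au-dessus d'une vari\'et\'e k\"ahl\'erienne compl\`ete}, Ann. Sci. \'Ec. Norm. Sup. 15 (1982).
\bibitem{DK} J.-P. Demailly, J. Koll\'ar, \emph{Semi-continuity of complex singularity exponents and K\"ahler-Einstein metrics on Fano orbifolds}, Ann. Sci. \'Ec. Norm. Sup. 34 (2001).
\bibitem{DS} R. Dervan, G. Sz\'ekelyhidi, \emph{The K\"ahler-Ricci flow and optimal degenerations}, J. Differential Geom. 116 (2020).
\bibitem{DT} E. Di Nezza, S. Trapani, \emph{Monge-Amp\`ere measures on contact sets}, Math. Res. Lett. 28 (2021).
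\bibitem{EZ} C. Esparza, J. Zhang, \emph{A Matsushima theorem, uniqueness and K-polystability for K\"ahler-Ricci shrinkers}, arXiv:2610.03592.
\bibitem{EGZ} P. Eyssidieux, V. Guedj, A. Zeriahi, \emph{Singular K\"ahler-Einstein metrics}, J. Amer. Math. Soc. 22 (2009).
\bibitem{GZ} Q. Guan, X. Zhou, \emph{A solution of an $L^2$ extension problem with an optimal estimate and applications}, Ann. of Math. 181 (2015).
\bibitem{HL} J. Han, C. Li, \emph{Algebraic uniqueness of K\"ahler-Ricci flow limits and optimal degenerations of Fano varieties}, Geom. Topol. 28 (2024).
\bibitem{HMQWZ} J. Han, M. Miao, L. Qi, L. Wang, T. Zhang, \emph{Stable degenerations of log Fano fibration germs}, arXiv:2603.09269.
\bibitem{He} W. He, \emph{K\"ahler-Ricci soliton and $H$-functional}, Asian J. Math. 20 (2016).
\bibitem{His} T. Hisamoto, \emph{Geometric flow, multiplier ideal sheaves and optimal destabilizer for a Fano manifold}, arXiv:1901.08480.
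\bibitem{Hor} L. H\"ormander, \emph{$L^2$ estimates and existence theorems for the $\bar\partial$ operator}, Acta Math. 113 (1965).
\bibitem{JM} M. Jonsson, M. Musta\c t\u a, \emph{Valuations and asymptotic invariants for sequences of ideals}, Ann. Inst. Fourier 62 (2012).
\bibitem{Lem} L. Lempert, \emph{The principle of least action in the space of K\"ahler potentials}, Math. Res. Lett. 29 (2022).
\bibitem{Li} C. Li, \emph{Minimizing normalized volumes of valuations}, Math. Z. 289 (2018).
\bibitem{RWN} J. Ross, D. Witt Nystr\"om, \emph{Analytic test configurations and geodesic rays}, J. Symplectic Geom. 12 (2014).
\bibitem{Rub} Y. Rubinstein, \emph{Some discretizations of geometric evolution equations and the Ricci iteration on the space of K\"ahler metrics}, Adv. Math. 218 (2008).
\bibitem{SZ} S. Sun, J. Zhang, \emph{K\"ahler-Ricci shrinkers and Fano fibrations}, arXiv:2410.09661.
\bibitem{TZZZ} G. Tian, S. Zhang, Z. Zhang, X. Zhu, \emph{Perelman's entropy and K\"ahler-Ricci flow on a Fano manifold}, Trans. Amer. Math. Soc. 365 (2013).
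\bibitem{Xu} C. Xu, \emph{A minimizing valuation is quasi-monomial}, Ann. of Math. 191 (2020).
\bibitem{XZ} C. Xu, Z. Zhuang, \emph{Uniqueness of the minimizer of the normalized volume function}, Camb. J. Math. 9 (2021).
\end{thebibliography}

\end{document}
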